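\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\mq}{\mathfrak m_q}
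\newcommand{\dXY}{\delta_{X\hookrightarrow Y}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\act}{act}

\title[Sharp discretization for uniformly convex targets]{The Sharp Exponent in
Bourgain's Discretization Theorem for Uniformly Convex Targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal exponent in Bourgain's discretization theorem for
uniformly convex targets. If \(Y\) has martingale cotype \(q\) and an
\(n\)-dimensional normed space \(X\) embeds into \(Y\) with bounded
distortion, then that distortion is determined, up to a factor \(1+\eps\),
by any net of mesh \(\exp(-Cn^{q/2}\log n)\) in the unit ball of \(X\). Mesh
\(\exp(-Cn^q\log n)\) is enough for every \(X\). The earlier bounds were
doubly exponential. The exponent \(q/2\) cannot be lowered: for a suitable
equivalent norm on \(\ell_q\), mesh \(\exp(-cn^{q/2})\) is necessary in
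infinitely many dimensions. In particular, no polynomial bound holds even
for a renorming of Hilbert space. The proofs use an operator-valued
martingale, localized ridge functions, and the cubical Sperner lemma.
\end{abstract}

\maketitle

\section{Introduction and main results}

Recall that the distortion \(c_Y(\mathcal M)\) of a metric space
\((\mathcal M,d)\) in a Banach space \(Y\) is the infimum of those \(D\) for
which some \(f:\mathcal M\to Y\) satisfies
\[
 D^{-1}d(x,y)\leq\norm{f(x)-f(y)}_Y\leq d(x,y)\qquad(x,y\in\mathcal M).
\]
All spaces are real. If \(X\) is a finite-dimensional normed space and \(Y\)
is reflexive, Lipschitz maps \(X\to Y\) are differentiable almost everywhere
\cite{BL}, so \(c_Y(X)\) can be computed with linear maps. A
\(\delta\)-net in the unit ball \(B_X\) is a maximal \(\delta\)-separated
subset. Following \cite{GNS}, for \(0<\eps<1\) we define the
\emph{discretization modulus} \(\dXY(\eps)\) to be the supremum of those
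\(\delta\in(0,1)\) for which every \(\delta\)-net \(\cN\) in \(B_X\) satisfies
\begin{equation}\label{eq:modulus}
 c_Y(\cN)\geq(1-\eps)\,c_Y(X).
\end{equation}
The positivity of this modulus implies Ribe's theorem \cite{Ribe}. Its size
tells us how large a finite metric space must be in order to carry the linear
geometry of \(X\).

For one invariant, the corresponding quantity is the scaling parameter \(m\)
in the metric cotype inequality of Mendel and Naor \cite{MN}, which detects
Rademacher cotype \(q\) on the torus \(\Z_m^n\). They showed that
\(m=O(n^{1/q})\) suffices in \(K\)-convex spaces. Giladi, Mendel, and Naor
\cite{GMN} obtained \(m=O(n^{1+1/q})\) in general, by a smoothing procedure
which they compared with Bourgain's work on nets. The sharp scale was
recently established for \(L_1\) by Cheng, Wang, and Xiang \cite{CWX}, and for
the trace class by Jiao, Luo, and Wu \cite{JLW}. Thus cotype is already
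visible on grids of polynomial side. Bourgain's discretization problem asks
at what scale the whole linear structure becomes visible.

Bourgain \cite{Bourgain} proved, in the form given by Giladi, Naor, and
Schechtman \cite{GNS}, that
\begin{equation}\label{eq:Bourgain}
 \dXY(\eps)\geq\exp\bigl(-(c_Y(X)/\eps)^{Cn}\bigr),\qquad n=\dim X.
\end{equation}
When \(Y\) is infinite-dimensional, the theorems of John and Dvoretzky give
\(c_Y(X)\leq\sqrt n\). For \(Y=L_p\) the modulus is at least
\(c\eps^2n^{-5/2}\) \cite{GNS}; see \cite{OR} for the reach of that argument.
In the other direction, the example in \cite{GNS} gives an upper bound of
order \(1/n\), and its authors conjectured that Bourgain's estimate can be
improved.

The case of uniformly convex targets was taken up by Li and Naor \cite{LN},
by Hyt\"onen, Li, and Naor \cite{HLN} for UMD spaces, and by Hyt\"onen and
Naor \cite{HN}, all through quantitative affine approximation. These works
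recover doubly exponential bounds. As noted in \cite[Section~1.1]{HN},
\eqref{eq:Bourgain} remained the best estimate known for uniformly convex
\(Y\).

We show that for these targets the correct answer is a single exponential,
and we identify its exponent.

For \(2\leq q<\infty\), let \(\mq(Y)\) be the least constant such that every
\(Y\)-valued martingale satisfies
\begin{equation}\label{eq:martingale-cotype}
 \sum_{j\geq1}\E\norm{M_j-M_{j-1}}_Y^q\leq\mq(Y)^q\sup_j\E\norm{M_j}_Y^q.
\end{equation}
If it is finite, \(Y\) has \emph{martingale cotype} \(q\). By Pisier's theorem
\cite{Pisier}, this holds for some \(q\) exactly when \(Y\) has an equivalent
uniformly convex norm. Every space isomorphic to \(\ell_q\) has martingale
cotype \(q\).

\begin{theorem}\label{thm:upper}
There is a universal constant \(C\) such that, for every \(2\leq q<\infty\),
every infinite-dimensional Banach space \(Y\) of martingale cotype \(q\),
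every \(n\)-dimensional normed space \(X\), and every \(0<\eps<1\),
\begin{equation}\label{eq:upper}
 \log\frac1{\dXY(\eps)}
 \leq\left(\frac{C\,\mq(Y)\,c_Y(X)}{\eps}\right)^{q}n^{q/2}\log\frac{2n}{\eps}.
\end{equation}
\end{theorem}

For fixed \(Y\) and \(\eps\), the right-hand side is \(O(n^q\log n)\) for all
\(X\), and \(O(n^{q/2}\log n)\) when \(c_Y(X)\) is bounded. The second
estimate is optimal apart from the logarithm.

\begin{theorem}\label{thm:lower}
For every \(2\leq q<\infty\) there are \(c>0\) and a Banach space \(Y\)
isomorphic to \(\ell_q\) with the following property. For infinitely many
\(n\), some \(n\)-dimensional normed space \(X\) satisfies \(c_Y(X)\leq2\) and
\[
 \dXY(1/50)\leq\exp(-cn^{q/2}).
\]
\end{theorem}

\begin{corollary}\label{cor:exponent}
Fix \(2\leq q<\infty\) and \(0<\eps\leq1/50\). The least \(\theta\) such that
every infinite-dimensional \(Y\) of martingale cotype \(q\) satisfies
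\[
 \inf\bigl\{\dXY(\eps):\dim X=n,\ c_Y(X)\leq2\bigr\}
 \geq\exp\bigl(-n^{\theta+o(1)}\bigr)\qquad(n\to\infty)
\]
is \(\theta=q/2\).
\end{corollary}

Thus the polynomial bound for \(L_q\), and in particular for Hilbert space,
does not survive a change to an equivalent norm. The problem is often stated
with \(\eps=1/2\). The next result shows that, uniformly over targets, no
constant loss of distortion restores a polynomial bound.

\begin{theorem}\label{thm:any-loss}
For every integer \(D\geq2\) there is \(c=c(D)>0\), and for every
\(2\leq q<\infty\) there is \(C=C(q,D)\), such that the following holds for all
\(n\geq C\). There are an \(n\)-dimensional normed space \(X\) and a space
\(Y\), \(C\)-isomorphic to \(\ell_q\), with
\[
 D\leq c_Y(X)\leq2D,
\]
while every \(\exp(-n^{cq})\)-separated subset of \(B_X\) has distortion at
most \(1+1/D\) in \(Y\).
\end{theorem}

We do not settle three points: whether the logarithm in \eqref{eq:upper} is
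needed, the sharp dependence on \(c_Y(X)\), and whether the norm in
Theorem~\ref{thm:any-loss} can be chosen independently of \(n\), as it is in
Theorem~\ref{thm:lower}.

Here is an outline of the proofs. For the upper bound, we replace the
embedding of the net by a Lipschitz map and average its derivative over balls
of decreasing radii. This gives an operator-valued martingale. The smoothing,
and the fact that each direction is expanded on average, are Bourgain's; the
use of martingale cotype to find a quiet scale follows the approach of
\cite{HN}. The new point is that affine approximation on a ball is
unnecessary. It is enough that the martingale take one step that is small in
operator norm, and John's theorem produces such a step without a union bound
over directions.

For the lower bounds, we replace a linear functional \(\ip{\cdot}{s}\) by a
\emph{test}: a family of ridge functions in the direction \(s\), cut off to
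balls of a few prescribed radii and flattened on a thin periodic set of
slabs. A test reproduces \(|\ip{x-y}{s}|\) for all pairs of points of a fine
net. A linear map, however, acts on a test roughly like the derivative
averaged against a measure. If the measure is spread out, the cutoffs miss
it; if it is concentrated, it can be hidden in the slabs. We assign different
scales to different blocks of directions, and use the cubical Sperner lemma
\cite{Kuhn} to find a block where both things happen. Each block uses only
boundedly many scales, so \(\ell_q\) has room for about \(n^{q/2}\) blocks.
Flattening on thin sets is a familiar device in the construction of
nondifferentiable Lipschitz functions; see \cite{ACP}. Finally, a random
choice of norm, with a counting argument in the tradition of Gluskin
\cite{Gluskin}, prevents a linear map from compensating for a failed test.

Tests and random norms are developed in Section~\ref{sec:tests}. The theorems
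are proved in Section~\ref{sec:proofs}; the proof of the upper bound does not
use Section~\ref{sec:tests}.

\section{Localized ridge functions}\label{sec:tests}

We write \(|\cdot|\) for Euclidean norms. Let \(\cD\) be a finite indexed
family of Lipschitz functions on a Euclidean space \(H\), and let \(J\in\N\).
A combination \(\sum_{i=1}^Jc_i\phi_i\) of members of \(\cD\) is
\emph{admissible} if it is \(1\)-Lipschitz and all \(|c_i|\leq1\). For
\(x\in H\) and \(y\in\R^\cD\), set
\[
 G(x)=(\phi(x))_{\phi\in\cD},\qquad
 \norm{y}_*=\sup\Bigl\{\Bigl|\sum_{i=1}^Jc_iy_{\phi_i}\Bigr|:
 \sum_{i=1}^Jc_i\phi_i\text{ is admissible}\Bigr\}.
\]
Then
\begin{equation}\label{eq:star}
 \norm{G(x)-G(x')}_*\leq|x-x'|,\qquad \norm{y}_*\leq J\norm{y}_\infty.
\end{equation}
A \emph{test} \(\alpha\) consists of a unit vector \(s_\alpha\in H\) and a
subfamily \(\cD_\alpha\subseteq\cD\). We put
\(Q_\alpha(y)=\max_{\phi\in\cD_\alpha}|y_\phi|\).

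\begin{proposition}\label{prop:tests}
Let \(2\leq q<\infty\), \(M\in\N\), and \(0<\gamma<1\), and put
\(\tau=(1+\gamma)/\sqrt{M+1}\). There are \(k,J\geq2\) and \(C\geq1\),
depending only on \(q,M,\gamma\), with the following property. Let
\(d,L\in\N\) satisfy \((L+2)^M\leq d^{q/2}\), and let \(H=\ell_2^{dk}\). Then
there are a family \(\cD\) with \(\log|\cD|\leq Cd^{q/2}\) and a finite set
\(\cS\) of tests such that, for \(\alpha\) uniform on \(\cS\):
\begin{enumerate}
\item[(i)] \(\norm{G(x)-G(x')}_q\leq C|x-x'|\) for \(x,x'\in H\).
\item[(ii)] \(\E_\alpha|\ip{h}{s_\alpha}|^q\leq Cd^{-q/2}|h|^q\) for \(h\in H\).
\item[(iii)] For every \(\alpha\in\cS\) and all \(x,x'\in B_H\),
\[
 \bigl|Q_\alpha(G(x)-G(x'))-|\ip{x-x'}{s_\alpha}|\bigr|
 \leq\gamma|x-x'|+2^{2-L}.
\]
\item[(iv)] If \(n\in\N\) and \(T:\ell_2^n\to\R^\cD\) is linear with
\(\norm{Th}_*\leq|h|\) for all \(h\), then
\[
 \Prob_\alpha\bigl(Q_\alpha(Th)\leq\tau|h|\text{ for all }h\bigr)
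 \geq\frac1{CL^M}.
\]
\end{enumerate}
\end{proposition}

Property (iii) says that the nonlinear map \(G\) passes every test down to
scale \(2^{-L}\). Property (iv) says that every linear map fails some of them.

\subsection{Construction of the tests}

We fix the constants in the following order:
\[
 \eta=\frac{\gamma}{M+2},\qquad R=\frac2\eta,\qquad
 w=\frac1{\lceil16M^3/\eta\rceil},\qquad
 \ell=\Bigl\lceil\log_2\frac{4R}w\Bigr\rceil,\qquad
 \Lambda=\Bigl(\frac{6R2^\ell}{w}\Bigr)^2.
\]
Choose an integer \(J_0>16(M+1)\Lambda^2\), and set \(J=2J_0\) and
\(k=M^2J_0\). For \(a\in\Z\), let \(t_a=2^{2-a}\). Until the end of the proof
of Proposition~\ref{prop:tests}, \(C\) denotes constants depending only on
\(q,M,\gamma\).

An \(N\times d\) matrix of independent random signs has expected norm at most
\(C\max\{\sqrt d,N^{1/q}\}\) from \(\ell_2^d\) to \(\ell_q^N\) \cite{BGN}. Hence
there are \(\lfloor d^{q/2}\rfloor\) unit vectors \(z_b\in\ell_2^d\) with
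\(\sum_b|\ip{u}{z_b}|^q\leq C|u|^q\) for all \(u\). Write
\(H=\ell_2^d\otimes\ell_2^k\). The \emph{block} \(b\) has the \(k\) orthonormal
\emph{directions} \(z_b\otimes e_1,\ldots,z_b\otimes e_k\), and \(P_b\) is the
orthogonal projection onto their span. Since \(q\geq2\), Minkowski's
inequality gives
\begin{equation}\label{eq:blocks}
 \sum_b|P_bh|^q\leq C|h|^q\qquad(h\in H).
\end{equation}

Arrange the blocks into as many disjoint copies of the grid
\(\cG=\{0,\ldots,L+1\}^M\) as possible, and discard the others. At least
\(d^{q/2}/4\) blocks remain. We describe the construction in one copy;
\(\cD\) and \(\cS\) are the disjoint unions over all copies.

For \(b\in\cG\) and an integer \(r\geq0\), define the seminorm
\[
 |x|_{b,r}=\max\{|P_{b'}x|:b'\in\cG,\ \norm{b'-b}_\infty\leq r\}\leq|x|.
\]
The coordinates of \(b\) determine the scales that it uses:
\[
 A^*(b)=\{b_i,\ b_i-\ell:1\leq i\leq M\},\qquad
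 A(b)=\bigl(\{1\}\cup A^*(b)\bigr)\cap[1,L].
\]
For \(a\in A(b)\), let \(\cN_{b,a}\) be a maximal subset of \(B_H\) whose
mutual \(|\cdot|_{b,M}\)-distances exceed \(t_a\). A \emph{pattern} is a union
of at most \(2M^2\) sets of the form \([(u-1)w,(u+1)w]+\Z\) with \(u\in\Z\).
There are at most \(C\) patterns.

Given \(b\in\cG\), a direction \(s\) of \(b\), a pattern \(U\), an index
\(a\in A(b)\), and a center \(p\in\cN_{b,a}\), put \(t=t_a\) and
\begin{align*}
 E&=\bigcup_{a'\in A^*(b),\ a'>a}t_{a'}U,\\
 \Psi(u)&=\int_{\ip ps}^u\1_{[\ip ps-2t,\,\ip ps+2t]\setminus E}(v)\,dv,\\
 \kappa(x)&=\Bigl(1-\frac{|x-p|_{b,M}}{Rt}\Bigr)_+.
\end{align*}
The associated \emph{ridge function} and \emph{bump} are
\[
 \phi(x)=\kappa(x)\Psi(\ip xs),\qquad \chi(x)=Rt\,\kappa(x).
\]
The family \(\cD\) consists of all ridge functions and bumps, indexed by their
parameters. There is one test \(\alpha\) for each triple \((b,s,U)\). Its
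vector is \(s_\alpha=s\), and \(\cD_\alpha\) consists of the ridge functions
with these parameters and arbitrary \(a\) and \(p\).

Each bump is \(1\)-Lipschitz. Since \(|\Psi|\leq2t\) and \(2/R=\eta\),
\begin{equation}\label{eq:product}
 \Bigl|\phi(x)-\phi(x')-\kappa(x)\bigl(\Psi(\ip xs)-\Psi(\ip{x'}s)\bigr)\Bigr|
 \leq\eta\,|x-x'|_{b,M}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:tests}(i)--(iii)]
The seminorm \(|\cdot|_{b,M}\) has rank at most \(k'=k(2M+1)^M\). Comparison of
volumes shows that \(|\cN_{b,a}|\leq(1+2^L)^{k'}\), and that every point of
\(H\) is within \(|\cdot|_{b,M}\)-distance \(Rt_a\) of at most \((2R+1)^{k'}\)
centers in \(\cN_{b,a}\). The first bound gives \(\log|\cD|\leq Cd^{q/2}\). The
second shows that, at each point, at most \(C\) functions belonging to the
block \(b\) are nonzero. By \eqref{eq:product}, all of them are
\(2\)-Lipschitz for \(|\cdot|_{b,M}\). Therefore
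\[
 \norm{G(x)-G(x')}_q^q\leq C\sum_b|x-x'|_{b,M}^q\leq C\sum_b|P_b(x-x')|^q,
\]
and (i) follows from \eqref{eq:blocks}. So does (ii), since all blocks carry
the same number of tests.

For (iii), let \(\alpha=(b,s,U)\) and \(h=x-x'\). By \eqref{eq:product},
\(Q_\alpha(G(x)-G(x'))\leq|\ip hs|+\eta|h|\). For the lower estimate we may
assume \(|h|\geq t_L\). Since \(t_1=2\), there is a largest \(a\in A(b)\) with
\(t_a\geq|h|\). Every \(a'\in A^*(b)\) with \(a'>a\) then satisfies
\(t_{a'}\leq|h|\): this follows from maximality if \(a'\leq L\), and from
\(|h|\geq t_L\) otherwise. An interval of length at most \(|h|\) is covered by
at most \(2|h|/t_{a'}\) periods of \(t_{a'}U\), so it meets this set in measure
at most \(8M^2w|h|\). Hence it meets \(E\) in measure at most
\(16M^3w|h|\leq\eta|h|\).

Choose \(p\in\cN_{b,a}\) with \(|x-p|_{b,M}\leq t_a\). Then
\(\kappa(x)\geq1-\eta\), and both \(\ip xs\) and \(\ip{x'}s\) lie within
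\(2t_a\) of \(\ip ps\). Thus
\(|\Psi(\ip xs)-\Psi(\ip{x'}s)|\geq|\ip hs|-\eta|h|\), and \eqref{eq:product}
gives
\[
 |\phi(x)-\phi(x')|\geq|\ip hs|-3\eta|h|\geq|\ip hs|-\gamma|h|.\qedhere
\]
\end{proof}

\subsection{Finding a failed test}

We use the following form of the cubical Sperner lemma \cite{Kuhn}, and
include its short proof.

\begin{lemma}\label{lem:Sperner}
Let \(S_1,\ldots,S_M\subseteq\cG\). Suppose that \(S_i\) contains every \(b\)
with \(b_i=0\) and no \(b\) with \(b_i=L+1\). Then some
\(b\notin S_1\cup\cdots\cup S_M\) is at \(\ell_\infty\)-distance at most \(1\)
from each \(S_i\).
\end{lemma}

\begin{proof}
Let \(g(b)=e_i\) if \(i\) is the least index with \(b\in S_i\), and let
\(g(b)=-(1,\ldots,1)\) if there is no such index. Extend \(g\) multilinearly to
each unit cube of \([0,L+1]^M\). Then \(g_i\geq0\) on the face \(x_i=0\) and
\(g_i\leq0\) on the face \(x_i=L+1\). By the Poincar\'e--Miranda theorem, \(g\)
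vanishes somewhere. A convex combination of
\(e_1,\ldots,e_M,-(1,\ldots,1)\) is zero only if all these vectors occur in
it. Hence they all occur at the vertices of one unit cube.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tests}(iv)]
Let \(v_\phi\in\ell_2^n\) be the rows of \(T\), so that
\((Th)_\phi=\ip{v_\phi}h\). Call a ridge function \emph{heavy} if
\(|v_\phi|>\tau\). Each copy of the grid carries at most \(CL^M\) tests. It is
therefore enough to find, in each copy, a test containing no heavy function.
Fix one copy.

By assumption, \(|\sum_ic_iv_{\phi_i}|\leq1\) for every admissible combination.
We will use this after rescaling and averaging over signs.

For a ridge function \(\phi\) with parameters as above, define its \emph{ball}
and its \emph{active set} by
\[
 B(\phi)=\{x:|x-p|_{b,M}\leq Rt\},\qquad
 \act(\phi)=\{x\in B(\phi):\ip xs\notin E\}.
\]
The product rule gives \(|\nabla\phi|\leq\1_{\act(\phi)}+\eta\) almost
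everywhere. A \emph{separated \(i\)-tuple} is a list of \(i\) heavy functions
with pairwise disjoint active sets.

There is no separated \((M+1)\)-tuple. Indeed, every signed sum of its members
would have Lipschitz constant at most \(1+(M+1)\eta\leq1+\gamma\). Averaging
over the signs would give
\[
 (M+1)\tau^2<\sum_{j=1}^{M+1}|v_{\phi_j}|^2
 =\E\Bigl|\sum_{j=1}^{M+1}\pm v_{\phi_j}\Bigr|^2\leq(1+\gamma)^2,
\]
contrary to the definition of \(\tau\).

\emph{Choice of the block.}
Define \(S_i\subseteq\cG\) as follows. Points with \(b_i=0\) belong to \(S_i\),
and points with \(b_i=L+1\) do not. If \(1\leq b_i\leq L\), put \(b\) in
\(S_i\) when there is a separated \(i\)-tuple each of whose members \(\phi'\),
with center \(p'\), satisfies
\[
 |x-p'|_{b,M+1-i}\leq Rt_{b_i}\qquad(x\in B(\phi')).
\]
The members of the tuple may belong to any blocks of this copy.

Let \(b\) be given by Lemma~\ref{lem:Sperner}. Suppose that \(b_i\geq2\), and
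let \(b'\in S_i\) be a neighbor of \(b\). Then \(1\leq b'_i\leq L\),
\(t_{b'_i}\leq2t_{b_i}\), and \(|\cdot|_{b,M-i}\leq|\cdot|_{b',M+1-i}\). Hence
there is a separated \(i\)-tuple \(\cF_i\) such that
\begin{equation}\label{eq:Fi}
 |x-p'|_{b,M-i}\leq2Rt_{b_i}\qquad(\phi'\in\cF_i,\ x\in B(\phi')),
\end{equation}
where again \(p'\) is the center of \(\phi'\). Let \(\cF_0\) be the empty list.

\emph{Choice of the patterns.}
For each direction \(s\) of \(b\), choose a pattern \(U_s\) containing the
closed \(w/2\)-neighborhoods of all the numbers
\[
 \frac{\ip{p'}s}{t_{b_i}},\qquad\frac{\ip{p'}s}{t_{b_i-\ell}}
 \qquad(b_i\geq2,\ \phi'\in\cF_i).
\]
This is possible because there are at most \(2M^2\) such numbers. We claim
that one of the \(k\) tests \((b,s,U_s)\) contains no heavy function.

Suppose that \((b,s,U_s)\) contains a heavy function \(\phi\), at scale
\(t=t_a\). Let \(i\in\{0,\ldots,M\}\) be maximal with \(b_1,\ldots,b_i>a\). If
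\(i\geq1\), then \(b_i\geq2\) and \(2t_{b_i}\leq t\). So \(\cF_i\) is defined,
and by \eqref{eq:Fi} the ball of each member of \(\cF_i\cup\{\phi\}\) lies
within \(|\cdot|_{b,M-i}\)-distance \(Rt\) of its center.

The list \(\cF_i\cup\{\phi\}\) is not separated. For \(i=M\) this was shown
above. For \(i<M\) we have \(1\leq b_{i+1}\leq a\leq L\), hence
\(t\leq t_{b_{i+1}}\), and a separated list would place \(b\) in \(S_{i+1}\).
Thus \(i\geq1\), and
\begin{equation}\label{eq:meet}
 \act(\phi)\cap\act(\phi')\neq\varnothing\quad\text{for some }\phi'\in\cF_i.
\end{equation}

If \(b_i-\ell>a\), the set \(E\) used for \(\phi\) contains
\(t_{b_i-\ell}U_s\). This set contains the interval about \(\ip{p'}s\) of
radius \(w2^\ell t_{b_i}/2\geq2Rt_{b_i}\). By \eqref{eq:Fi}, we would have
\(\ip xs\in E\) for all \(x\in B(\phi')\), contradicting \eqref{eq:meet}.
Therefore \(t\leq2^\ell t_{b_i}\). Since the balls of \(\phi\) and \(\phi'\)
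intersect,
\begin{equation}\label{eq:near}
 |P_b(x-p')|\leq2Rt+2Rt_{b_i}\leq3R2^\ell t_{b_i}\qquad(x\in B(\phi)).
\end{equation}
On the other hand, \(b_i>a\) gives \(t_{b_i}U_s\subseteq E\). So \(\Psi\) is
constant on the interval about \(\ip{p'}s\) of radius \(wt_{b_i}/2\). Subtract
this constant by setting
\[
 \widetilde\phi=\phi-c\chi,\qquad c=\frac{\Psi(\ip{p'}s)}{Rt},\qquad|c|\leq\eta.
\]
The function \(\widetilde\phi\) is \(2\)-Lipschitz, it vanishes off
\(B(\phi)\), and
\begin{equation}\label{eq:off-center}
 \widetilde\phi(x)\neq0\quad\Longrightarrow\quad|\ip{x-p'}s|>wt_{b_i}/2.
\end{equation}
As \(\chi\) is \(1\)-Lipschitz, \(|v_\chi|\leq1\). Hence
\(\widetilde v=v_\phi-cv_\chi\) satisfies
\(|\widetilde v|\geq\tau-\eta\geq\tau/2\).

\emph{Choice of the direction.}
Assume that all \(k=M^2J_0\) tests contain a heavy function. There are at most
\(M^2\) pairs \((i,\phi')\), so \(J_0\) different directions produce the same
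pair. Denote the resulting functions and vectors by \(\widetilde\phi_j\) and
\(\widetilde v_j\), \(1\leq j\leq J_0\). The directions are orthonormal and lie
in the range of \(P_b\). By \eqref{eq:near}, \eqref{eq:off-center}, and
Bessel's inequality, at most \(\Lambda\) of the \(\widetilde\phi_j\) are
nonzero at any point. The gradient of a Lipschitz function vanishes almost
everywhere on its zero set, so every sum \(\sum_j\pm\widetilde\phi_j\) is
\(2\Lambda\)-Lipschitz. After division by \(2\Lambda\), it is an admissible
combination of \(J=2J_0\) members of \(\cD\). Averaging over signs gives
\[
 \frac{J_0}{4(M+1)}\leq\frac{J_0\tau^2}4
 \leq\sum_{j=1}^{J_0}|\widetilde v_j|^2\leq4\Lambda^2.
\]
This contradicts the choice of \(J_0\), and proves the claim.
\end{proof}

\subsection{Random norms}

A failed test does not yet exclude a linear embedding, because another
functional might detect the direction that the test has lost. We rule this
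out by counting. Two seminorms on \(\ell_2^n\) are \emph{\(\xi\)-close} if they
differ by at most \(\xi|h|\) at every \(h\).

\begin{lemma}\label{lem:counting}
Fix \(2\leq q<\infty\) and \(a,\xi>0\). Consider all operators \(T=(T_i)\) of
norm at most \(a\) from \(\ell_2^n\) into countable \(\ell_q\)-sums of Euclidean
spaces. There is \(C=C(q,a,\xi)\) such that:
\begin{enumerate}
\item[(i)] At most \(Cn^{q/2}\) components \(T_i\) have norm greater than
\(\xi\).
\item[(ii)] The seminorms \(h\mapsto\norm{Th}\) can be divided into at most
\(\exp(Cn^{q+1})\) classes, in each of which any two are \(\xi\)-close.
\item[(iii)] If \(\log|I|\leq an^{q/2}\), the operators with values in
\(\ell_q(I)\) can be divided into at most \(\exp(Cn^{q+1})\) classes, in each
of which corresponding rows differ by at most \(2\xi\).
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\(\norm{T_i}^q\leq(\sum_j|T_ie_j|^2)^{q/2}\leq n^{q/2-1}\sum_j|T_ie_j|^q\).
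Summing over \(i\) gives \(\sum_i\norm{T_i}^q\leq a^qn^{q/2}\), which proves
(i).

The range of \(T\) is isometric to a subspace of \(L_q\). By Schechtman's
theorem \cite{Schechtman}, for each \(\eps>0\) every \(n\)-dimensional subspace
of \(L_q\) is \((1+\eps)\)-isomorphic to a subspace of \(\ell_q^N\) with
\(N\leq C(q,\eps)n^{q/2+1}\). Thus our seminorm is \(\xi/4\)-close to one
defined by an operator \(\ell_2^n\to\ell_q^N\) of norm at most \(a\). These
operators form a ball in a space of dimension \(nN\), which has a
\(\xi/4\)-net of size \(e^{CnN}\). Since \(q/2+2\leq q+1\), this proves (ii).

For (iii), record the indices of the rows of norm greater than \(\xi\), and for
each of them a nearest point in a \(\xi\)-net of \(aB_{\ell_2^n}\). By (i), there
are at most \((1+|I|e^{Cn})^{Cn^{q/2}}\) records.
\end{proof}

Let \(\Omega\) be a finite set with its uniform probability. Suppose that each
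\(\omega\in\Omega\) comes with a unit vector \(\theta_\omega\in\ell_2^n\) and a
seminorm \(\nu_\omega\) on \(\ell_2^n\). A \emph{profile} is a family
\((p_0,(p_\omega)_{\omega\in\Omega})\) of seminorms on \(\ell_2^n\). Two
profiles are \(\xi\)-close if their corresponding members are.

\begin{lemma}\label{lem:random}
Let \(\cE\) be a finite set of profiles, and let \(\beta,\rho,\xi>0\). Assume
that
\begin{enumerate}
\item[(a)] \(\Prob_\omega(\nu_{\omega'}(\theta_\omega)>1)\leq\beta\) for every
\(\omega'\in\Omega\);
\item[(b)] \(\Prob_\omega(p_\omega(\theta_\omega)\leq1)\geq\rho\) for every
profile in \(\cE\).
\end{enumerate}
Let \(N^3\beta\leq1/e\), choose \(\omega_1,\ldots,\omega_N\in\Omega\)
independently, and put
\begin{equation}\label{eq:X}
 \norm x_X=\max\{|x|,\nu_{\omega_1}(x),\ldots,\nu_{\omega_N}(x)\}.
\end{equation}
With probability at least \(1-2|\cE|e^{-\rho N/8}\), the following holds for
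every profile in \(\cE\). If
\(p=\max\{p_0,p_{\omega_1},\ldots,p_{\omega_N}\}\) satisfies
\(p\leq\norm\cdot_X+\xi|\cdot|\), then
\(\min_ip(\theta_{\omega_i})\leq1+\xi\).
\end{lemma}

\begin{proof}
Fix a profile, and write \(p_j=p_{\omega_j}\) and
\(\theta_j=\theta_{\omega_j}\) for \(1\leq j\leq N\). Call a seminorm \(p'\)
\emph{small} if \(\Prob_\omega(p'(\theta_\omega)>1+\xi)\leq N\beta\). Say that
\(j\in\{0,\ldots,N\}\) \emph{covers} \(i\in\{1,\ldots,N\}\) if \(j\neq i\), the
seminorm \(p_j\) is small, and \(p_j(\theta_i)>1+\xi\).

By (b) and Chernoff's bound, outside an event of probability
\(e^{-\rho N/8}\), at least \(\rho N/2\) indices satisfy
\(p_i(\theta_i)\leq1\).

Suppose that at least \(\rho N/2\) indices are covered, and join each of them
to one index covering it. Every subgraph of this graph has at most as many
edges as vertices, so the graph is \(3\)-colorable. Hence there is a set \(I\)
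of \(u=\lceil\rho N/6\rceil\) indices, each covered by an index outside \(I\).
For fixed \(I\), condition on \((\omega_j)_{j\notin I}\). The indices in \(I\)
are then covered from outside independently, each with probability at most
\(N\cdot N\beta\). The total probability is at most
\[
 N^u(N^2\beta)^u\leq e^{-u}\leq e^{-\rho N/8}.
\]
Thus, outside an event of probability \(2e^{-\rho N/8}\), some uncovered index
\(i\) satisfies \(p_i(\theta_i)\leq1\).

For every choice of the \(\omega_j\), (a) gives
\(\Prob_\omega(\norm{\theta_\omega}_X>1)\leq N\beta\). So if
\(p\leq\norm\cdot_X+\xi|\cdot|\), all of \(p_0,\ldots,p_N\) are small, and the
index just found satisfies \(p(\theta_i)\leq1+\xi\). A union bound over
\(\cE\) finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first prove the upper bound. We then use Section~\ref{sec:tests} in two
ways: to obtain an arbitrarily large loss of distortion, and to obtain the
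sharp exponent in a single space.

\subsection{The upper bound}

We need Bourgain's almost extension theorem \cite{Bourgain}, in the form
obtained in \cite[Section~2]{GNS} by the method of Begun \cite{Begun}. Let
\(\dim X=n\), \(0<\eps_1<1/8\), and \(\delta<\eps_1/(4n)\). If \(\cN\) is a
\(\delta\)-net in \(B_X\) and \(f:\cN\to Y\) is \(1\)-Lipschitz, then there is a
Lipschitz map \(F:X\to Y\) that is \((1+\eps_1)\)-Lipschitz on \(\frac12B_X\)
and satisfies \(\norm{F(x)-f(x)}\leq9n\delta/\eps_1\) on \(\cN\).

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put \(D=c_Y(X)\leq\sqrt n\), and set
\[
 \eps_1=\frac\eps{10},\qquad\sigma=\frac{\eps_1}{34nD},\qquad
 L=\Bigl\lceil\Bigl(\frac{2\mq(Y)D\sqrt n}{\eps_1}\Bigr)^q\Bigr\rceil,\qquad
 r_j=\sigma^{2j}.
\]
We show that \eqref{eq:modulus} holds whenever \(\delta\leq\sigma^{2L+3}\).
This implies \eqref{eq:upper}.

If it fails, put \(D'=(1-\eps)D>1\) and take a \(1\)-Lipschitz map
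\(f:\cN\to Y\) with \(\norm{f(x)-f(y)}\geq\norm{x-y}/D'\). Let \(F\) be its almost
extension. Replacing points by nearby points of \(\cN\), and using
\(n\delta/\eps_1\leq r_{L+1}\), we get
\begin{equation}\label{eq:F-lower}
 \norm{F(x)-F(y)}\geq\frac{\norm{x-y}}{D'}-24r_{L+1}\qquad(x,y\in\tfrac14B_X).
\end{equation}
All points at which \(F\) is evaluated below lie in \(\frac14B_X\).

Let \(Z_1,\ldots,Z_{L+1}\) be independent, with \(Z_j\) uniform on \(r_jB_X\).
For \(0\leq j\leq L\), define
\[
 F_j(x)=\E F(x+Z_{j+1}+\cdots+Z_{L+1}),\qquad A_j=F_j'(Z_1+\cdots+Z_j).
\]
The space \(Y\) is reflexive, so \(F\) is differentiable almost everywhere.
Hence \(F_j\) is continuously differentiable, and
\[
 A_j=\E\bigl[F'(Z_1+\cdots+Z_{L+1})\bigm|Z_1,\ldots,Z_j\bigr].
\]
Thus \((A_j)\) is a martingale of operators \(X\to Y\) with
\(\norm{A_j}\leq1+\eps_1\leq2\).

We first check that each direction is expanded on average. Fix
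\(1\leq j\leq L\), a possible value \(z\) of \(Z_1+\cdots+Z_{j-1}\), and
\(h\in X\) of norm one. At the points in question,
\(\norm{F_j-F}\leq4r_{j+1}\). Applying \eqref{eq:F-lower} to a segment of
length \(\sigma r_j\), we obtain
\[
 \frac1{\sigma r_j}\int_0^{\sigma r_j}\E\norm{F_j'(z+Z_j+uh)h}\,du
 \geq\frac1{D'}-\frac{32r_{j+1}}{\sigma r_j}=\frac1{D'}-32\sigma.
\]
For \(0\leq u\leq\sigma r_j\), the laws of \(Z_j\) and \(Z_j+uh\) are at total
variation distance at most \(1-(1-\sigma)^n\leq n\sigma\). Therefore
\begin{equation}\label{eq:expanded}
 \E\norm{F_j'(z+Z_j)h}\geq\frac1{D'}-34n\sigma\geq\frac{1-\eps_1}{D'}.
\end{equation}

Next we find a step that is small in operator norm. Give \(X\) the Euclidean
structure of the ellipsoid of minimal volume containing \(B_X\), so that
\(|x|\leq\norm x\). By John's theorem there are vectors \(u_i\) with
\(\norm{u_i}=|u_i|=1\) and weights \(c_i>0\) with \(\sum_ic_i=n\) such that
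\(x=\sum_ic_i\ip x{u_i}u_i\) for all \(x\). For every operator \(S:X\to Y\), the
Cauchy--Schwarz and Jensen inequalities give
\[
 \norm S\leq\Bigl(\sum_ic_i\norm{Su_i}^2\Bigr)^{1/2}
 \leq\sqrt n\,\Bigl(\sum_i\frac{c_i}n\norm{Su_i}^q\Bigr)^{1/q}.
\]
Applying \eqref{eq:martingale-cotype} to each martingale \((A_ju_i)_j\) yields
\[
 \sum_{j=1}^L\E\norm{A_j-A_{j-1}}^q\leq\bigl(2\mq(Y)\sqrt n\bigr)^q.
\]
By the choice of \(L\), there are \(j\) and a value \(z\) of
\(Z_1+\cdots+Z_{j-1}\) for which
\[
 \E\norm{F_j'(z+Z_j)-F_{j-1}'(z)}\leq\eps_1/D.
\]
Together with \eqref{eq:expanded}, this shows that \(T=F_{j-1}'(z)\) satisfies
\[
 \frac{1-2\eps_1}{D'}\norm h\leq\norm{Th}\leq(1+\eps_1)\norm h\qquad(h\in X).
\]
Hence \(D\leq\frac{1+\eps_1}{1-2\eps_1}(1-\eps)D<D\), a contradiction.
\end{proof}

\subsection{An arbitrary loss of distortion}

In both constructions, the target is an infinite-dimensional \(\ell_q\)-sum of
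finite-dimensional Euclidean spaces, with an equivalent norm. We write
\(\norm\cdot_q\) for the norm of the sum. Such a sum is isomorphic to
\(\ell_q\), with a constant depending only on \(q\) \cite{Pelczynski}.

To get a large loss, we use several tests at once. Two random choices of
tests then overlap in only a small fraction of their directions.

\begin{proof}[Proof of Theorem~\ref{thm:any-loss}]
Set
\[
 K=2D,\qquad m=40K,\qquad M=4K^4m,\qquad\gamma=\frac1{8KD},\qquad\xi=\frac12.
\]
Then \(K^2\sqrt m\,\tau\leq1\). Let \(n\) be large, and apply
Proposition~\ref{prop:tests} with \(d=\lfloor n/(mk)\rfloor\) and
\(L=\lfloor d^{q/(Mm)}\rfloor\). Constants may now depend on \(q\) and \(D\).
Regard \(H^m\) as a coordinate subspace of \(\ell_2^n\), and write
\(x_1,\ldots,x_m\in H\) for the corresponding components of \(x\).

Let \(Z\) be the \(\ell_q\)-sum of \(\ell_2^n\), of \(m\) copies of
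\(\ell_q(\cD)\), and of \(\ell_q\). Denote the first \(m+1\) components of
\(y\in Z\) by \(y_0,\ldots,y_m\), and define
\begin{align*}
 F(x)&=(x,G(x_1),\ldots,G(x_m),0),\\
 \norm y_Z&=\max\{\lambda\norm y_q,\ |y_0|,\ \norm{y_1}_*,\ldots,\norm{y_m}_*\}.
\end{align*}
Here \(\lambda=1/(1+C)\), with \(C\) from Proposition~\ref{prop:tests}. By part
(i) of that proposition and \eqref{eq:star}, \(F\) is an isometry from
\(\ell_2^n\) into \((Z,\norm\cdot_Z)\).

For \(\omega=(\alpha_1,\ldots,\alpha_m)\in\Omega=\cS^m\), let
\(\theta_\omega=m^{-1/2}(s_{\alpha_1},\ldots,s_{\alpha_m})\) and
\[
 \nu_\omega(x)=\frac K{\sqrt m}\sum_{j=1}^m|\ip{x_j}{s_{\alpha_j}}|,\qquad
 Q_\omega(y)=\frac K{\sqrt m}\sum_{j=1}^mQ_{\alpha_j}(y_j).
\]
Then \(\nu_\omega\leq K|\cdot|\) and \(\nu_\omega(\theta_\omega)=K\). If
\(\nu_{\omega'}(\theta_\omega)>1\), more than \(m/(2K)=20\) of the numbers
\(|\ip{s_{\alpha_j}}{s_{\alpha'_j}}|\) exceed \(1/(2K)\). By
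Proposition~\ref{prop:tests}(ii) and independence, condition (a) of
Lemma~\ref{lem:random} holds with \(\beta=Cd^{-10q}\).

To an operator \(T:\ell_2^n\to Z\) with \(\norm{Th}_Z\leq K|h|\), associate the
profile \(p_0(h)=\norm{Th}_Z\), \(p_\omega=Q_\omega\circ T\). By
Proposition~\ref{prop:tests}(iv), with probability at least
\(\rho=(CL^M)^{-m}\geq C^{-m}d^{-q}\), all \(m\) tests fail. In that case
\[
 p_\omega(\theta_\omega)\leq\frac K{\sqrt m}\cdot m\cdot K\tau\leq1.
\]
Thus these profiles satisfy condition (b). Apply
Lemma~\ref{lem:counting}(ii) to \(\norm{T\cdot}_q\) and \(|(T\cdot)_0|\), and
Lemma~\ref{lem:counting}(iii) to the other \(m\) components. Changing every row
by at most \(\xi'\) changes the seminorms defined by \(\norm\cdot_*\) and
\(Q_\omega\) by at most \(C\xi'|h|\). Hence there is a set \(\cE\) of these
profiles, with \(\log|\cE|\leq Cn^{q+1}\), such that every one of them is
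\(\xi\)-close to a member of \(\cE\).

Take \(N=\lfloor d^{3q}\rfloor\). For large \(n\) we have \(N^3\beta\leq1/e\) and
\(\rho N/8>\log(2|\cE|)\), since \(2q>q+1\). Choose
\(\omega_1,\ldots,\omega_N\) satisfying the conclusion of
Lemma~\ref{lem:random}, define \(X\) by \eqref{eq:X}, and let \(Y\) be \(Z\) with
the norm
\[
 \norm y_Y=\max\{\norm y_Z,Q_{\omega_1}(y),\ldots,Q_{\omega_N}(y)\}.
\]
This norm lies between \(\lambda\norm y_q\) and \((J+K\sqrt m)\norm y_q\), so
\(Y\) is \(C\)-isomorphic to \(\ell_q\). Since
\(|x|\leq\norm x_X\leq K|x|\), Dvoretzky's theorem gives \(c_Y(X)\leq2D\).

Let \(T:X\to Y\) have norm at most one. Then \(\norm{Th}_Z\leq K|h|\), so its
profile is \(\xi\)-close to a member of \(\cE\). The seminorm \(p\) that
Lemma~\ref{lem:random} associates with this member is \(\xi\)-close to
\(\norm{T\cdot}_Y\). Thus some \(i\) satisfies
\(\norm{T\theta_{\omega_i}}_Y\leq1+2\xi=2\), whereas
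\(\norm{\theta_{\omega_i}}_X=K\). It follows that \(c_Y(X)\geq D\).

Finally, let \(x,x'\in B_X\) and \(h=x-x'\). Proposition~\ref{prop:tests}(iii)
gives
\[
 \bigl|\norm{F(x)-F(x')}_Y-\norm h_X\bigr|\leq K\gamma|h|+K\sqrt m\,2^{2-L}.
\]
If \(\norm h_X\geq\delta:=\sqrt m\,2^{2-L}/\gamma\), the right-hand side is at
most \(\norm h_X/(4D)\). So \(F\) has distortion at most \(1+1/D\) on every
\(\delta\)-separated subset of \(B_X\). For large \(n\),
\(\delta\leq\exp(-n^{cq})\) with \(c=1/(2Mm)\), which depends only on \(D\).
\end{proof}

\subsection{The sharp exponent}

To keep the exponent \(q/2\), we take \(M=1\) and use all the blocks in one
grid. We distinguish different copies of a test by adding a random linear
functional in separate variables.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Proposition~\ref{prop:tests} with \(M=1\) and \(\gamma=10^{-3}\), and let
\(k,J,C\) be its constants. Set
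\[
 \xi=10^{-3},\qquad K=\frac{\sqrt{17}}4,\qquad\lambda=\frac1{1+C},\qquad
 A=\Bigl(\frac q2+2\Bigr)J+1.
\]
From now on, constants depend only on \(q\). Call a seminorm on \(\ell_2^n\)
\emph{simple} if it is the maximum of at most \(n^A\) seminorms of the kind
considered in Lemma~\ref{lem:counting}(ii), with \(a=2\).

\emph{One dimension.}
Let \(d\) be large, \(L=\lfloor d^{q/2}\rfloor-2\), and \(n=2dk\), so that
\(\ell_2^n=H\oplus H\). Let \(Z_n=\ell_2^n\oplus_q\ell_q(\cD)\), with elements
\(y=(y_0,y_1)\), and define \(F_n(x,z)=((x,z),G(x))\). Let \(\Omega\) consist of
the pairs \(\omega=(\alpha,\zeta)\), where \(\alpha\in\cS\) and the \emph{tag}
\(\zeta\in H\) has all coordinates equal to \(\pm(dk)^{-1/2}\). Put
\(\theta_\omega=K^{-1}(s_\alpha,\zeta/4)\) and
\[
 \nu_\omega(x,z)=|\ip x{s_\alpha}|+\tfrac14|\ip z\zeta|,\qquad
 Q_\omega(y)=Q_\alpha(y_1)+\tfrac14|\ip{y_0}{(0,\zeta)}|.
\]
Again \(\nu_\omega\leq K|\cdot|\) and \(\nu_\omega(\theta_\omega)=K\). If
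\(|\ip\zeta{\zeta'}|\leq2/5\), then
\(\nu_{\omega'}(\theta_\omega)\leq1.025/K<1\). By Hoeffding's inequality,
condition (a) of Lemma~\ref{lem:random} holds with \(\beta=2e^{-n/25}\).

Consider all profiles in which \(p_0\) is simple and
\(p_\omega=Q_\omega\circ T\), where \(T=(T_0,T_1):\ell_2^n\to Z_n\) satisfies
\begin{equation}\label{eq:own}
 \max\{\lambda\norm{Th}_q,\ |T_0h|,\ \norm{T_1h}_*\}\leq K|h|\qquad(h\in\ell_2^n).
\end{equation}
By Proposition~\ref{prop:tests}(iv), with probability at least
\(\rho=1/(CL)\geq n^{-q/2}/C\) we have
\[
 p_\omega(\theta_\omega)\leq K(\tau+\tfrac14)<1.
\]
Lemma~\ref{lem:counting}, together with a net for \(T_0\), gives a set \(\cE\) of
these profiles, with \(\log|\cE|\leq Cn^{A+q+1}\), such that every one of them
is \(\xi/2\)-close to a member of \(\cE\).

Take \(N=\lceil n^{A+2q+2}\rceil\). For large \(n\), the conclusion of
Lemma~\ref{lem:random} holds with probability tending to one. So does the
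event that
\begin{equation}\label{eq:tags}
 |\ip{\zeta_i}{\zeta_{i'}}|\leq n^{-1/3}\qquad(i\neq i'),
\end{equation}
whose complement has probability at most \(2N^2e^{-n^{1/3}/4}\). Fix
\(\omega_1,\ldots,\omega_N\) with both properties. Define \(X_n\) by
\eqref{eq:X}, and on \(Z_n\) put
\[
 \norm y_{(n)}=\max\{|y_0|,\ \norm{y_1}_*,\
 Q_{\omega_1}(y),\ldots,Q_{\omega_N}(y)\}\leq J\norm y_q.
\]

\emph{The space \(Y\).}
Choose large dimensions \(n_1<n_2<\cdots\) of this form, so that
\(n_{j+1}\geq n_j^6\) and \(n_{j+1}\) exceeds the total number of tags chosen in
the dimensions \(n_1,\ldots,n_j\). Let \(Y\) be the \(\ell_q\)-sum of the spaces
\(Z_{n_j}\), with the equivalent norm
\[
 \norm{(y^j)_j}_Y=\max\Bigl\{\lambda\norm{(y^j)_j}_q,\
 \sup_j\norm{y^j}_{(n_j)}\Bigr\}.
\]
Fix a large \(j\), and write \(n=n_j\) and \(X=X_n\). By Dvoretzky's theorem,
\(c_Y(X)\leq K<2\).

Let \(T:X\to Y\) have norm at most one, with components
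\(T^i=(T^i_0,T^i_1):\ell_2^n\to Z_{n_i}\). Then \(\norm{Th}_Y\leq K|h|\), so
\(T^j\) satisfies \eqref{eq:own}. Moreover, \(\norm{T\cdot}_Y\) is the maximum
of the seminorms \(Q_\omega\circ T^j\) chosen in dimension \(n\) and of
\[
 p_0(h)=\max\Bigl\{\lambda\norm{Th}_q,\ |T_0^jh|,\ \norm{T_1^jh}_*,\
 \sup_{i\neq j}\norm{T^ih}_{(n_i)}\Bigr\}.
\]
We claim that \(p_0\) is \(\xi/2\)-close to a simple seminorm.

Put \(\xi'=\xi/(4J)\). By a \emph{row} we mean either a row of one of the
operators \(T_1^i\), or a vector \((T_0^i)^*(0,\zeta)\), where \(i\neq j\) and
\(\zeta\) is a tag chosen in dimension \(n_i\). Call an operator \(T_0^i\), or a
row, \emph{large} if its norm exceeds \(\xi'\). By Lemma~\ref{lem:counting}(i),
there are at most \(Cn^{q/2}\) large operators \(T_0^i\), and at most
\(Cn^{q/2}\) large rows of the first kind. The indices \(i<j\) contribute at
most \(n\) rows of the second kind.

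For \(i>j\), any \(n^2\) of the tags have a Gram matrix of norm at most \(2\), by
\eqref{eq:tags} and \(n_i\geq n^6\). The squared norms of the corresponding
rows therefore sum to at most twice the squared Hilbert--Schmidt norm of
\(T_0^i\), which is at most \(8n\). For large \(n\), it follows that fewer than
\(n^2\) of these rows are large, and none is large unless \(T_0^i\) is. In
total, there are at most \(Cn^{q/2+2}\) large rows.

Apart from \(\lambda\norm{T\cdot}_q\) and the seminorms \(|T_0^i\cdot|\), the
seminorm \(p_0\) is a supremum of functions \(|\ip vh|\), where \(v\) is a
combination of at most \(J\) rows with coefficients in \([-1,1]\). All rows have
norm at most \(K/\lambda\). Discard the operators \(T_0^i\) and the rows that
are not large, and round the coefficients toward zero to multiples of
\(\lambda\xi'/K\). This changes \(p_0(h)\) by at most
\(2J\xi'|h|=\xi|h|/2\). What remains is a maximum of at most
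\(Cn^{(q/2+2)J}\leq n^A\) seminorms, each bounded by \(2|\cdot|\). This proves
the claim.

\emph{Conclusion.}
The profile formed by \(p_0\) and the seminorms \(Q_\omega\circ T^j\) is
\(\xi\)-close to a member of \(\cE\). As in the preceding proof,
Lemma~\ref{lem:random} gives a vector \(\theta\) with \(\norm\theta_X=K\) and
\(\norm{T\theta}_Y\leq1+2\xi\). Hence
\[
 c_Y(X)\geq\frac K{1+2\xi}>1.028.
\]
On the other hand, regard \(F_n\) as a map into \(Y\). By \eqref{eq:star} and
Proposition~\ref{prop:tests}(i) and (iii), all \(u,u'\in B_X\) satisfy
\[
 \bigl|\norm{F_n(u)-F_n(u')}_Y-\norm{u-u'}_X\bigr|
 \leq\gamma\norm{u-u'}_X+2^{2-L}.
\]
So for every \(\delta\geq2^{2-L}/\gamma\), each \(\delta\)-net \(\cN\) in \(B_X\)
satisfies
\[
 c_Y(\cN)\leq\frac{1+2\gamma}{1-2\gamma}<1.005<\frac{49}{50}\,c_Y(X).
\]
Since \(L=\lfloor(n/2k)^{q/2}\rfloor-2\), we obtain
\(\dXY(1/50)\leq\exp(-cn^{q/2})\) for all large \(j\).
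\end{proof}

\begin{remark}
The norm in Theorem~\ref{thm:lower} can itself be taken uniformly convex.
Replace it by \((\norm y_Y^q+\mu^q\norm y_q^q)^{1/q}\) with \(\mu>0\) small. By
Clarkson's inequality, the new norm has modulus of convexity of power type
\(q\). All distortions change by a factor of at most \(1+\mu/\lambda\), which
the strict inequalities above allow.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Theorem~\ref{thm:upper} shows that \(\theta=q/2\) has the required property.
The modulus \(\dXY(\eps)\) is nondecreasing in \(\eps\), and the space \(Y\) of
Theorem~\ref{thm:lower} has martingale cotype \(q\). Hence that theorem
excludes every \(\theta<q/2\).
\end{proof}

\end{document}
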